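# Intersections of holonomy varieties: growth, distribution, and Baba's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baba proved that the holonomy varieties of two distinct marked Riemann surfaces of genus $g$ meet in infinitely many points, and conjectured that these points accumulate on the whole Thurston boundary. We prove the conjecture. We also prove a local equidistribution law, which gives at least $cR^{3g-3}$ transverse intersections of size at most $R$ in every open cone of directions. For oppositely oriented surfaces we prove an upper bound of the same order.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, and put $n=3g-3$. Let $\mathcal T,\mathcal T^*$ be the Teichmüller spaces for the two orientations, and let $\chi$ be the $\mathrm{PSL}_2\mathbb C$-character variety, of dimension $2n$.

For $X\in\mathcal T\cup\mathcal T^*$, let $Q(X)$ be the space of holomorphic quadratic differentials, with norm $\|q\|=\int|q|$. In the Fuchsian coordinate, the equation $\psi''=q\psi$ defines a projective structure with Schwarzian $-2q$ and holonomy $\operatorname{hol}_X(q)$. The map $\operatorname{hol}_X$ is an embedding, and its image is the *holonomy variety* $\chi_X$. We identify $\chi_X\cap\chi_Y$ with
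$$I(X,Y)=\{(q,q')\in Q(X)\times Q(Y):\operatorname{hol}_X(q)=\operatorname{hol}_Y(q')\}.$$
The *size* of $p=(q,q')$ is $|p|=\|q\|+\|q'\|$.

### Previous results

For $X\neq Y$, Baba proved that $I(X,Y)$ is discrete [B1] and infinite [B2]. He conjectured that its accumulation set in the Morgan–Shalen boundary contains the Thurston boundary [B2, Conjecture 1.1]. I know of no stronger result for general pairs.

More is known when $Y$ is the complex conjugate $\bar X$. Each structure on $X$ with real holonomy gives a point of $I(X,\bar X)$. These structures were studied by Faltings [F] and Goldman [G] and located asymptotically by Dumas [D1]. Faltings' transversality theorem was recently extended to higher rank [DW]. The boundary of a single holonomy variety is studied in [D4, CT].

### New results

Let $F(q)$ be the vertical measured foliation of $q$, with transverse measure $|\operatorname{Re}\sqrt q|$. By Hubbard–Masur [HM], there is a homeomorphism $\kappa:Q(X)\to Q(Y)$ with $F(\kappa q)=F(q)$.

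Let $\phi_X(\lambda)\in Q(X)$ have horizontal foliation $\lambda$. Let $\nu_X$ be the image under $\phi_X$ of the Thurston measure $\lim_{t\to\infty} t^{-2n}\sum_M\delta_{M/t}$, where $M$ runs over integral multicurves. By a theorem of Mirzakhani (see [D3, §5]), the number $b_g=\nu_X\{\|q\|\le1\}$ does not depend on $X$.

**Theorem A.** *Let $X,Y\in\mathcal T\cup\mathcal T^*$ be distinct.*

1. *Every point of the Thurston boundary is a limit of transverse intersection points of $\chi_X$ and $\chi_Y$. In particular, Baba's conjecture holds.*
2. *For each nonempty open cone in $Q(X)$ there is $c>0$ such that, for all large $R$, at least $cR^n$ transverse points $(q,q')\in I(X,Y)$ of size at most $R$ have $q$ in that cone.*
3. *There are an open set $Q^\circ\subset Q(X)$ of full Lebesgue measure and a positive real-analytic function $D_{X,Y}$ on $Q^\circ$ with the following property. For each $q_1\in Q^\circ$, the point $(q_1,\kappa q_1)$ has a neighbourhood $O$ such that all points of $I(X,Y)\cap RO$ are transverse for large $R$, and*
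$$\lim_{R\to\infty}R^{-n}\sum_{p\in I(X,Y)}\zeta(p/R)=\int\zeta(q,\kappa q)\,D_{X,Y}(q)\,d\nu_X(q)\qquad(\zeta\in C_c(O)).$$

The density $D_{X,Y}$ is the determinant (6.2) below.

**Theorem B.** *Let $X\in\mathcal T$ and $Y\in\mathcal T^*$, and let $d$ be the Teichmüller distance from $X$ to $\bar Y$. Let $N(R)$ count the points of $I(X,Y)$ of size at most $R$, with intersection multiplicity. Put $c_g=(2/\pi^2)^nb_g$. Then*
$$c_g\,e^{-nd}\le\liminf_{R\to\infty}\frac{N(R)}{R^n}\le\limsup_{R\to\infty}\frac{N(R)}{R^n}\le c_g\,e^{nd}.$$

For opposite orientations, the growth therefore has exact order $R^{3g-3}$, with or without multiplicities. I do not prove an upper bound for equal orientations, nor that the limit in Theorem B exists when $d>0$.

The proofs do not use [B1, B2]. We use the standard facts that holonomies are nonelementary and that holonomy is a local biholomorphism from the space of all marked projective structures to the smooth locus of $\chi$; see [D2].

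## 2. The conjugate pair

Call $q\in Q(X)$ *real* if its holonomy preserves a circle. Note that $\operatorname{hol}_{\bar X}(\bar u)=\overline{\operatorname{hol}_X(u)}$.

**Proposition 2.1.** *We have $I(X,\bar X)=\{(q,\bar q):q\text{ real}\}$, and all these points are transverse.*

The first assertion rules out the non-real pairs suggested in the last remark of [B2]. It is in the spirit of the reality of the spectrum in [EFK], and I claim no priority for it. The transversality is essentially due to Faltings.

*Proof.* Let $(q,\bar u)\in I(X,\bar X)$. On the upper half-plane take developing maps $f$ (holomorphic) and $f^*$ (antiholomorphic) with the same holonomy $\rho$. Put
$$\psi=(f,1)/\sqrt{f_z},\qquad\psi^*=(f^*,1)/\sqrt{f^*_{\bar z}},\qquad\Delta=\det(\psi,\psi^*).$$
Then $\Delta$ is smooth and not identically zero. It satisfies $\Delta\circ\gamma=\pm|\gamma'|\Delta$ for deck transformations $\gamma$, as well as $\Delta_{zz}=q\Delta$ and $(\bar\Delta)_{zz}=u\bar\Delta$. The form
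$$\big(\bar\Delta\,\Delta_z-\Delta\,(\bar\Delta)_z\big)\,\overline{(q-u)}\,d\bar z$$
descends to $X$, and its differential is $|q-u|^2|\Delta|^2dz\wedge d\bar z$. Stokes' theorem gives $q=u$.

Hence $f^*=j\circ f$ for an anti-Möbius map $j$ commuting with $\rho$. Since $\rho$ is nonelementary, $j^2=1$ and $j$ has a fixed point. So $j$ is the reflection in an invariant circle. The converse inclusion is clear.

For transversality, normalize so that $f^*=\bar f$. In $T_\rho\chi=H^1(S,\operatorname{Sym}^2\mathbb C^2)$, the two tangent spaces consist of the classes of $v\,\psi^2dz$ and of $\bar w\,(\psi^*)^2d\bar z$, for $v,w\in Q(X)$. Each is isotropic for the cup product. The pairing between them is a nonzero multiple of $\int v\bar w\,\Delta^2\,dx\,dy$. This is nondegenerate because $\Delta^2=-4(\operatorname{Im}f)^2/|f'|^2$. So the two spaces meet only in $0$. ∎

The real structures are exactly those with grafting lamination $\pi M$, where $M$ is an integral multicurve (cf. [F, G]). We recall why. The preimage of the invariant circle is a closed 1-manifold in $X$. On each complementary component, the hyperbolic metric of the two discs pulls back to a complete metric, so each lift of the component develops bijectively onto a disc. No component is a disc, since its neighbour would then be a disc and $X$ a sphere. Every end is therefore a funnel, and the two funnels along each curve form a grafting annulus of angle $\pi$. Conversely, bending by multiples of $\pi$ preserves a plane.

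For each measured lamination $\lambda$, exactly one $q_\lambda\in Q(X)$ has grafting lamination $\lambda$ [SW]. In our normalization, Dumas' theorem [D1, Theorem 1.1] reads
$$\|4q_\lambda-\phi_X(\lambda)\|\le C_X\big(1+\|\phi_X(\lambda)\|^{1/2}\big).$$
Since $\phi_X(t\lambda)=t^2\phi_X(\lambda)$, it follows that
$$R^{-n}\sum_{q\text{ real}}\delta_{q/R}\longrightarrow(2/\pi)^{2n}\nu_X.\tag{2.1}$$
Together with Proposition 2.1, this proves Theorem B for $Y=\bar X$. Dumas' estimate also shows that every nonempty open cone in $Q(X)$ contains arbitrarily large differentials $q_{2\pi M}$. These have Fuchsian holonomy.

## 3. Periods and traces

Suppose $q$ has simple zeros. Let $\Sigma_q\to X$ be the branched double cover on which $\omega=\sqrt q$ is a holomorphic 1-form. Let $H=H^1(\Sigma_q,\mathbb R)^-$ be the anti-invariant cohomology, a symplectic space of dimension $2n$.

Identifying these spaces for nearby $q$ gives a holomorphic map $Z_X(q)=[\omega]\in H_{\mathbb C}$. Its derivative $u\mapsto[u/2\omega]$ is an isomorphism onto the Lagrangian subspace
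$$V_X(q)=H^{1,0}(\Sigma_q)^-.$$
In particular, $\operatorname{Re}Z_X$ is a local diffeomorphism to $H$.

Call $q$ *tame* if it has simple zeros and no vertical saddle connection. Call it *generic* if it has simple zeros and the coordinates of $\operatorname{Re}Z_X(q)$ in a rational basis are linearly independent over $\mathbb Q$. Generic differentials have full measure. They are tame, because a vertical saddle connection lifts to a cycle with nonzero, purely imaginary period.

A *positive loop* is a piecewise smooth loop avoiding the zeros, with a continuous branch of $\sqrt q$ whose real part is positive on the velocity. It lifts to a loop in $\Sigma_q$.

**Lemma 3.1.** *Let $q$ be tame.*

*(a) Every nontrivial free homotopy class contains a positive loop $\gamma$ with $\operatorname{Re}\int_\gamma\sqrt q=i(F(q),\gamma)$.*

*(b) There are positive loops $\gamma_1,\dots,\gamma_{2n}$ whose lifts give a basis of the dual space of $H$.*

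*Proof.* (a) A flat geodesic representative realizes the intersection number, and has no vertical segment. At a zero, the three vertical prongs bound three sectors of angle $\pi$. The geodesic makes angles at least $\pi$, so it enters and leaves through different sectors. These share a prong. Push the geodesic off the zero so that it crosses this prong transversely. The resulting loop is positive and has the same transverse measure.

(b) On $\Sigma_q$, choose a direction with positive real part in which there is no saddle connection. Every infinite forward trajectory in that direction is dense. Adding short segments at both ends, we can join any nonsingular point to any other by a positive path.

Represent any class in $H_1(\Sigma_q,\mathbb Z)$ by a polygon with nonvertical sides avoiding the zeros. Replace each negative side by a positive path with the same initial and terminal points. Each replacement adds the class of a positive loop, and the result is a positive loop. So positive loops span the homology. ∎

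The next lemma is the classical WKB estimate. Its use to relate holonomy to periods is familiar from [GMN].

**Lemma 3.2.** *Let $\gamma$ be a positive loop for $(X_0,q_0)$. Uniformly for $(X,q)$ near $(X_0,q_0)$, as $t\to+\infty$,*
$$\operatorname{tr}^2\operatorname{hol}_X(t^2q)(\gamma)=\exp\Big(2t\int_\gamma\sqrt q\Big)\big(1+O(1/t)\big).$$

*Proof.* Lift the loop to a path $z(s)$, $0\le s\le1$, from $z_0$ to $\gamma z_0$ in the upper half-plane, varying continuously with $X$. Put $r=\sqrt q$ and $a=r\,dz/ds$. Then $\operatorname{Re}a\ge c>0$ uniformly, and $r(\gamma z_0)\gamma'(z_0)=r(z_0)$.

If $\psi''=t^2q\psi$, the functions $y_\pm=\psi\pm\psi'/(tr)$ satisfy
$$\frac{dy_\pm}{ds}=\pm ta\,y_\pm\mp\frac12\frac{d\log r}{ds}(y_+-y_-).$$
Set $v_\pm=y_\pm\exp(-t\int_0^sa)$, and take initial data of norm one. Gronwall's inequality bounds $v$ uniformly in $t$. The equation for $v_-$ then gives $v_-(s)=O(e^{-2cts}+1/t)$. The equation for $v_+$ gives $v_+(1)=\pm\gamma'(z_0)^{1/2}v_+(0)+O(1/t)$.

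The monodromy is $\psi\mapsto(\psi\circ\gamma)(\gamma')^{-1/2}$. In the variables $y_\pm$, it is the transport just computed followed by $\gamma'(z_0)^{-1/2}\mathrm{Id}+O(1/t)$. Hence it equals $\pm e^{t\int a}(\operatorname{diag}(1,0)+O(1/t))$. ∎

Lemmas 3.1(a) and 3.2 give the following special case of [D4, Theorem B].

**Corollary 3.3.** *Suppose $q_k\to q$ with $q$ tame, and $t_k\to\infty$. For every $\gamma$, the translation length of $\operatorname{hol}_X(t_k^2q_k)(\gamma)$, divided by $t_k$, tends to $2\,i(F(q),\gamma)$. So these characters converge to $[F(q)]$ in the Morgan–Shalen compactification.*

## 4. Reduction to a lattice problem

Fix a generic $q_0\in Q(X)$ and loops $\gamma_j$ as in Lemma 3.1(b). Their lifts identify $H$ with $\mathbb R^{2n}$. Put $x_0=\operatorname{Re}Z_X(q_0)$.

For any $Y\in\mathcal T\cup\mathcal T^*$, put $q_0'=\kappa q_0$. The foliation $F(q_0)$ admits no Whitehead move. So there is a marking-preserving homeomorphism $h:X\to Y$ carrying the vertical measured foliation of $q_0$ to that of $q_0'$. It lifts to $\hat h:\Sigma_{q_0}\to\Sigma_{q_0'}$, matching the real parts of local primitives of $\omega$ and $\omega'$.

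Use $\hat h$ to identify the cohomologies. We obtain maps
$$Z_X:U\to\mathbb C^{2n},\qquad Z_Y:U'\to\mathbb C^{2n}$$
on small balls about $q_0$ and $q_0'$, with $\operatorname{Re}Z_Y(q_0')=x_0$. Fine polygons inscribed in the loops $h(\gamma_j)$ are positive for $q_0'$, and the coordinates of $Z_Y$ are the periods along them. Define
$$G(q,q')=Z_X(q)-Z_Y(q').$$

**Proposition 4.1.** *There is a finite-index subgroup $\Lambda\subset\mathbb Z^{2n}$, independent of $Y$, with the following property. After shrinking $U$ and $U'$, there are holomorphic maps $G_t:U\times U'\to\mathbb C^{2n}$, defined for large $t$ and converging uniformly to $G$, such that*
$$(t^2q,t^2q')\in I(X,Y)\iff G_t(q,q')\in\frac{\pi i}{t}\Lambda.$$
*Such an intersection is transverse exactly when $dG_t(q,q')$ is invertible.*

*Proof.* **Step 1: a logarithmic chart.** Consider the algebraic map
$$\tau=(\operatorname{tr}^2\gamma_1,\dots,\operatorname{tr}^2\gamma_{2n}):\chi\to\mathbb C^{2n}.$$
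Since $\dim\chi=2n$, there is a nonzero polynomial $P$ such that $\tau$ is a finite unramified covering over $\{P\ne0\}$, a priori possibly empty.

Since $q_0$ is generic, the exponent vectors of $P$ have distinct inner products with $x_0$. Take a small ball $B$ about $2x_0$ and a large $t_0$. Then one monomial of $P(e^w)$ dominates the sum of the others on the convex set
$$\Omega=\{w\in\mathbb C^{2n}:\operatorname{Re}w\in tB\text{ for some }t>t_0\}.$$
So each component $\mathcal C$ of $\tau^{-1}(\exp\Omega)$ is a connected finite covering of $\exp\Omega=\Omega/2\pi i\mathbb Z^{2n}$. Consequently there are a finite-index subgroup $\Lambda\subset\mathbb Z^{2n}$ and a holomorphic covering $\sigma:\Omega\to\mathcal C$ with
$$\tau\circ\sigma=\exp,\qquad\sigma(w)=\sigma(w')\iff w-w'\in2\pi i\Lambda.\tag{4.1}$$

**Step 2: all surfaces use the same component.** By Lemma 3.2, for small $U'$ and all large $t$, the sets $\operatorname{hol}_Y(t^2U')$ lie in $\tau^{-1}(\exp\Omega)$. By connectedness they lie in a single component $\mathcal C_Y$.

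The differential $q_0'$ depends continuously on $Y$ [HM], and Lemma 3.2 is locally uniform in the surface. Hence $\mathcal C_Y$ is locally constant in $Y$, and so constant on each of $\mathcal T$ and $\mathcal T^*$.

The component $\mathcal C_{\bar X}$ is the complex conjugate of $\mathcal C_X$. By the end of §2, $\mathcal C_X$ contains a Fuchsian character, which is fixed by conjugation. Thus $\mathcal C_{\bar X}=\mathcal C_X$, and all the $\mathcal C_Y$ coincide. Take $\sigma$ and $\Lambda$ for this component.

**Step 3: lifting.** Lift through $\sigma$, continuously in $(t,q)$ and $(t,q')$:
$$\operatorname{hol}_X(t^2q)=\sigma(L_X(t,q)),\qquad\operatorname{hol}_Y(t^2q')=\sigma(L_Y(t,q')).$$
By Lemma 3.2 and continuity, $L_X-2tZ_X$ stays within $O(1/t)$ of one fixed vector of $2\pi i\mathbb Z^{2n}$. The same holds for $Y$. Put $G_t=(L_X-L_Y)/2t$. Both assertions follow from (4.1), since $\sigma$ is a $2\pi i\Lambda$-periodic local biholomorphism. ∎

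## 5. Nondegeneracy

Shrink $U,U'$ so that $\operatorname{Re}Z_X$ and $\operatorname{Re}Z_Y$ are injective. For $x$ in a small ball about $x_0$, define $q(x)$, $q'(x)$ and $m(x)\in H$ by
$$\operatorname{Re}Z_X(q(x))=\operatorname{Re}Z_Y(q'(x))=x,\qquad G(q(x),q'(x))=i\,m(x).$$
These maps are real-analytic.

Write $V_X=\{v+iJ_Xv:v\in H\}$, and similarly for $Y$. Since $V_X$ and $V_Y$ are complex Lagrangian subspaces, $J_X$ and $J_Y$ square to $-1$ and lie in $\mathfrak{sp}(H)$. We have $dm=J_X-J_Y$. At $(q(x),q'(x))$,
$$dG\text{ is invertible}\iff V_X\cap V_Y=0\iff\det dm(x)\ne0.$$

**Proposition 5.1.** *If $X\ne Y$, then $\det dm$ is not identically zero.*

If the orientations are opposite, $\hat h$ reverses orientation. The Hermitian form $i\int\alpha\wedge\bar\alpha$ is then positive on $V_X$ and negative on $V_Y$, which proves the proposition. For the rest of this section, assume the orientations agree.

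**Lemma 5.2.** *If $X\neq Y$, then $m(x_0)\ne0$.*

*Proof* (compare [MW]). Suppose $m(x_0)=0$, so that $\hat h^*[\omega']=[\omega]$. The local functions $(\operatorname{Im}\int\omega')\circ\hat h-\operatorname{Im}\int\omega$ then glue to a continuous function $\eta$ on $\Sigma_{q_0}$. Add a constant to make $\eta$ odd under the covering involution. It then vanishes at the zeros of $\omega$.

For $0\le s\le1$, define $\hat h_s(y)$ by sliding $\hat h(y)$ along its vertical leaf through signed distance $-s\eta(y)$. If the leaf of $y$ ends at a zero, the signed heights of $y$ and $\hat h(y)$ above the corresponding zeros have the same sign and differ by $\eta(y)$. So the slide never meets a zero.

Thus $\hat h_s$ is a homotopy commuting with the involutions. The map $\hat h_1$ matches both the real and the imaginary parts of local primitives, so it is holomorphic. It descends to a holomorphic map $X\to Y$ homotopic to $h$. Hence $X=Y$. ∎

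**Lemma 5.3.** *At every $q$ with simple zeros, the derivative of $q\mapsto V_X(q)$ has kernel $\mathbb Cq$.*

*Proof.* Scaling $q$ does not change $V_X$. For the converse we compute the Donagi–Markman cubic.

The derivative of $[v/\omega]$ in the direction $u$ is the class of $-uv/2\omega^3$, a differential of the second kind. Near each zero $e$ of $q$, choose a coordinate with $q=z\,dz^2$, and put $z=y^2$. Then
$$uv/\omega^3=2uv\,y^{-2}dy,\qquad w/\omega=2w\,dy.$$
By the bilinear relations, the cup product of these two classes is a nonzero constant times $\sum_eu(e)v(e)w(e)$. If $u$ is in the kernel, this sum vanishes for all $v,w\in Q(X)$, because $V_X$ is isotropic. It suffices to deduce that $u$ vanishes at every zero of $q$.

If $g\ge3$, then $\deg K_X^2\ge2g+1$, so the products $vw$ span $H^0(K_X^4)$ by Castelnuovo's theorem. Sections of $K_X^4$ take arbitrary values at the zeros of $q$, because $H^1(K_X^2)=0$. This gives the claim.

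If $g=2$, every quadratic differential is invariant under the hyperelliptic involution. The zeros of $q$ form two conjugate pairs, and conjugate points contribute equally to the sum. Taking $v=w$ to vanish at exactly one pair gives the claim. ∎

Let $\mathfrak H$ be the Siegel space of $H$, and let $\varpi:\mathfrak H\to\mathcal A$ be its quotient by the symplectic group of the integral lattice. The family of Prym varieties defines an algebraic map $q\mapsto\varpi(V_X(q))$ on the set of differentials with simple zeros. It is invariant under scaling, so the Zariski closure $\mathcal M$ of its image has dimension at most $n-1$. We use two known results.

**Monodromy.** Baraglia [Bar] proves that the monodromy group of this family is generated by the symplectic transvections in the vectors of a single orbit, and that this orbit spans the lattice. Such a group is Zariski dense in the symplectic group [De, §4.4]. Outside a countable union of proper analytic subsets, the Mumford–Tate group of a fibre contains the connected algebraic monodromy group [An], and so equals $\mathrm{GSp}(H)$. Call such $q$ *Hodge generic*. Since the adjoint group of $\mathrm{GSp}(H)$ is simple, a weakly special subvariety of $\mathcal A$ through a Hodge generic point is either a point or all of $\mathcal A$.

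**Ax–Schanuel** [MPT, Theorem 1.1]. Let $\mathcal W\subset\mathfrak H\times\mathcal A$ be an algebraic subvariety, and let $\mathcal U$ be an irreducible component of its intersection with the graph of $\varpi$. If $\dim\mathcal W<\dim\mathcal U+\dim\mathcal A$, then the projection of $\mathcal U$ to $\mathcal A$ lies in a proper weakly special subvariety.

The use of this theorem to bound the rank of a real-analytic map is inspired by work on Betti maps [ACZ].

*Proof of Proposition 5.1.* Suppose $\det dm\equiv0$. By Lemma 5.2, there is an open set on which $m\neq0$ and $dm$ has constant rank. Choose $x_1$ in it with $q(x_1)$ Hodge generic. Let $\mathcal L$ be a small connected piece of the fibre of $m$ through $x_1$.

Locally the image of $m$ is a submanifold, so $\operatorname{im}dm$ is constant along $\mathcal L$. Since $dm\in\mathfrak{sp}(H)$, its kernel is the symplectic orthogonal of its image. Hence $K=\ker dm$ is also constant along $\mathcal L$.

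If $J_Xv=J_Yv$, then $J_X(J_Xv)=-v=J_Y(J_Xv)$. So $J_X$ preserves $K$ at every point of $\mathcal L$. Write $\dim K=2k$, with $k\geq1$. The map $dZ_X$ sends the tangent space of $q(\mathcal L)$ to the complex subspace $\{v+iJ_Xv:v\in K\}$. Therefore $q(\mathcal L)$ is a complex submanifold of dimension $k$.

The map $m$ is homogeneous of degree one, so $dm(x)\,x=m(x)\ne0$ and $x\notin K$. Hence $k\le n-1$, and $q(\mathcal L)$ is nowhere tangent to $\mathbb Cq$. By Lemma 5.3, $V_X$ is nonconstant on $q(\mathcal L)$.

Its values there lie in the set $\mathfrak H_K$ of complex structures preserving $K$. This set is cut out by the algebraic condition $\dim(V\cap K_{\mathbb C})\ge k$. It is the product of the Siegel spaces of $K$ and $K^\perp$, and so has codimension $k(n-k)\ge n-1$. Thus $\mathcal W=\mathfrak H_K\times\mathcal M$ satisfies
$$\dim\mathcal W\le\dim\mathcal A-k(n-k)+n-1\le\dim\mathcal A.$$
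The image of $q(\mathcal L)$ lies in a positive-dimensional component of the intersection of $\mathcal W$ with the graph of $\varpi$. Ax–Schanuel now gives a proper, positive-dimensional weakly special subvariety through a Hodge generic point. This is a contradiction. ∎

## 6. Proof of Theorem A

Keep the notation of §§4–5. By Proposition 5.1 and analyticity, $\det dm\ne0$ on an open subset of full measure in the ball about $x_0$.

Take $x_1$ in this subset. Then $G$ is biholomorphic near the closure of a small neighbourhood $O$ of $(q(x_1),q'(x_1))$. By Cauchy's estimates, $G_t\to G$ in $C^1$ there. So for large $t$ the map $G_t$ is biholomorphic on $O$, and $G_t^{-1}\to G^{-1}$ locally uniformly on $G(O)$. By Proposition 4.1, all points of $I(X,Y)\cap t^2O$ are transverse.

For $\zeta\in C_c(O)$, the same proposition gives
$$t^{-2n}\sum_{p\in I(X,Y)}\zeta(p/t^2)=t^{-2n}\sum_{\lambda\in\Lambda}(\zeta\circ G_t^{-1})(\pi i\lambda/t),$$
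where $\zeta\circ G_t^{-1}$ is extended by zero. The right side is a Riemann sum over $i\mathbb R^{2n}$, and $G^{-1}(i\mathbb R^{2n})$ is parametrized by $x\mapsto(q(x),q'(x))$. By change of variables, the sum converges to
$$\frac1{\pi^{2n}[\mathbb Z^{2n}:\Lambda]}\int\zeta(q(x),q'(x))\,|\det dm(x)|\,dx.\tag{6.1}$$

**The boundary points.** Suppose $q(x)$ is generic and $\det dm(x)\ne0$. Then $q'(x)$ is generic too. By (6.1), there are transverse points $p_k\in I(X,Y)$ and $t_k\to\infty$ with $p_k/t_k^2\to(q(x),q'(x))$. By Corollary 3.3, their holonomies converge to $[F(q(x))]$.

Applying the same corollary on $Y$ gives $F(q'(x))=F(q(x))$. By density and continuity, $q'(x)=\kappa q(x)$ for all $x$ in the ball.

**The constant.** The lattice $\Lambda$ does not depend on $Y$, so we may compute its index with $Y=\bar X$. In that case $q'(x)=\overline{q(x)}$ and $J_Y=-J_X$, so $|\det dm|=2^{2n}$. Comparing (6.1) with Proposition 2.1 and (2.1) gives $d\nu_X=dx/[\mathbb Z^{2n}:\Lambda]$ near $q_0$. After shrinking the ball, (6.1) is therefore the formula in part 3, with $R=t^2$ and
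$$D_{X,Y}=\pi^{-2n}\,|\det(J_X-J_Y)|.\tag{6.2}$$

**Conclusion.** Let $Q^\circ$ be the union, over all generic $q_0$, of the sets $\{q(x):\det dm(x)\neq0\}$. It is open. Countably many of the charts cover all generic differentials, so it has full measure. The functions (6.2) agree on overlaps, being densities of the same limit measure. This proves part 3.

Every nonempty open cone meets $Q^\circ$, which gives part 2. The classes $[F(q)]$ with $q\in Q^\circ$ generic are dense in the Thurston boundary, and accumulation sets are closed. This gives part 1. ∎

## 7. Proof of Theorem B

Let $\mathcal B$ be the space of pairs of projective structures, one of each orientation, with equal holonomy. It is a closed complex submanifold of dimension $2n$ in the space of all such pairs. The projection $\Psi:\mathcal B\to\mathcal T\times\mathcal T^*$ has fibres $I(X,Y)$.

**Proposition 7.1.** *There is a smooth function $W:\mathcal B\to\mathbb R$ with the following properties.*

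*(a) Along any smooth path, $|\dot W|\le2\|q\|\,|\dot X|+2\|q'\|\,|\dot Y|$, where $|\cdot|$ is the Teichmüller norm.*

*(b) $W(p)/|p|\to1$ as $|p|\to\infty$, uniformly over compact subsets of $\mathcal T\times\mathcal T^*$.*

The function $W$ is modelled on the renormalized volume of Krasnov–Schlenker [KS]. Our holonomies need not be discrete, so we derive the required formulas directly.

### 7.1. The volume between equivariant maps

Let $f:\tilde S\to\mathbb H^3=\mathrm{PSL}_2\mathbb C/\mathrm{PSU}(2)$ be smooth and $\rho$-equivariant. It pulls back a principal $\mathrm{PSU}(2)$-bundle to $S$. For a local lift $\tilde f$ to $\mathrm{PSL}_2\mathbb C$, write
$$\mathsf A=\tilde f^{-1}d\tilde f=A+\Phi,$$
with $A$ anti-Hermitian and $\Phi$ Hermitian. Then $A$ is a connection, $\Phi$ represents $df$, and flatness gives $d_A\Phi=0$.

For a smooth family $(\rho_t,f_t)$, identify the bundles and set
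$$\theta(\dot f)=-i\int_S\operatorname{tr}(\Phi\wedge\dot A).$$
Changing the identification adds a $d_A$-exact form to $\dot A$, so $\theta$ is well defined.

For two $\rho$-equivariant maps, let $\operatorname{Vol}(f_0,f_1)$ be the integral over $S\times[0,1]$ of the volume form pulled back by the geodesic homotopy. Fix a fundamental polygon $\Pi\subset\tilde S$.

**Lemma 7.2.** *With a suitable orientation of $\mathbb H^3$, in any smooth family,*
$$\frac d{dt}\operatorname{Vol}(f_0,f_1)=\theta(\dot f_1)-\theta(\dot f_0).\tag{7.1}$$
*Moreover,*
$$|\operatorname{Vol}(f_0,f_1)|\le\frac12\sum_{j=0,1}\big(\operatorname{Area}(f_j|_\Pi)+\operatorname{Length}(f_j|_{\partial\Pi})\big).\tag{7.2}$$

*Proof.* Let $s$ be the homotopy parameter. Choose lifts that are parallel in $s$, so that $\xi=\tilde f^{-1}\partial_s\tilde f$ is Hermitian. Then $\partial_s\mathsf A=d_{\mathsf A}\xi$, and in particular $\partial_sA=[\Phi,\xi]$. Hence
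$$\theta(\partial_sf)=-2i\int_S\operatorname{tr}(\Phi\wedge\Phi\,\xi).$$
The form $-2i\operatorname{tr}([\cdot,\cdot]\,\cdot)$ takes the value $1$ on the halved Pauli matrices, which form an orthonormal frame. It is therefore the volume form, and $\operatorname{Vol}=\int_0^1\theta(\partial_sf)\,ds$.

Since $d_{\mathsf A}\partial_t\mathsf A=0$, Stokes' theorem gives
$$\partial_s\theta(\partial_tf)-\partial_t\theta(\partial_sf)=\operatorname{Im}\int_S\operatorname{tr}(d_{\mathsf A}\xi\wedge\partial_t\mathsf A)=0.$$
Integrating in $s$ proves (7.1).

In the upper half-space, the volume form has the primitive $\pm dx_1\wedge dx_2/2x_3^2$, of norm $1/2$. So $|\operatorname{Vol}|$ is at most half the area of the homotopy restricted to $\partial(\Pi\times[0,1])$. A normal Jacobi field $j$ along a geodesic of length $\ell$ satisfies
$$\int_0^\ell|j|\le\tanh(\ell/2)\,(|j(0)|+|j(\ell)|).$$
Hence the lateral area is at most the sum of the two lengths. This proves (7.2). ∎

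### 7.2. Epstein maps

Take $q\in Q(X)$ and a smooth conformal metric $e^{2\varphi}|dz|^2$, written in the Fuchsian coordinate. Put $\hat q=q+\varphi_{zz}-\varphi_z^2$. For the hyperbolic metric, $\hat q=q$.

If $\psi''=q\psi$, direct differentiation shows that the column vector $y=\big(-e^{-\varphi/2}(\psi'+\varphi_z\psi),\ e^{\varphi/2}\psi\big)$ satisfies $dy+\mathsf Ay=0$, where
$$\mathsf A=\begin{pmatrix}a&\beta\\ \alpha&-a\end{pmatrix},\qquad a=\tfrac12(\bar\partial\varphi-\partial\varphi),\qquad\alpha=e^\varphi dz,\qquad\beta=e^{-\varphi}(\hat q\,dz+\varphi_{z\bar z}\,d\bar z).$$
Coordinate changes multiply $y$ by diagonal unitary matrices. So the inverse of a unimodular fundamental matrix defines a holonomy-equivariant map $f_X$ to $\mathbb H^3$, the Epstein map, with $\tilde f_X^{-1}d\tilde f_X=\mathsf A$. Its pullback metric is $|\alpha+\bar\beta|^2$.

Now vary all the data, and integrate using the complex orientation of $X$. Since $a$ is imaginary, $\Phi$ is off-diagonal, and
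$$\begin{aligned}\theta(\dot f_X)&=\frac12\operatorname{Im}\int(\beta+\bar\alpha)\wedge(\dot\alpha-\dot{\bar\beta})\\&=\operatorname{Im}\int\beta\wedge\dot\alpha+\frac14\frac d{dt}\operatorname{Im}\int\big(\bar\alpha\wedge\alpha-\beta\wedge\bar\beta+2\alpha\wedge\beta\big).\end{aligned}$$
By Gauss–Bonnet, $\int\alpha\wedge\beta$ is constant.

Write $\dot\alpha=e^\varphi((b+ic)\,dz+\mu\,d\bar z)$ with $b,c$ real. Here $\mu$ is a Beltrami differential representing $\dot X$, and $2b$ is the logarithmic derivative of the area form. With integrals taken against $dx\,dy$, we obtain
$$\theta(\dot f_X)=\dot E_X-2\operatorname{Re}\int\hat q\mu+2\int b\,\varphi_{z\bar z},\tag{7.3}$$
where
$$E_X=\frac12\int\Big(e^{2\varphi}+e^{-2\varphi}\big(|\hat q|^2-\varphi_{z\bar z}^2\big)\Big).$$

### 7.3. Proof of Proposition 7.1

Given a point of $\mathcal B$ and conformal metrics on $X$ and $Y$, put
$$\widehat W=E_X+E_Y-\operatorname{Vol}(f_Y,f_X).$$
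The orientation of $Y$ is opposite to that of $S$. So (7.1) and (7.3) give
$$\frac d{dt}\widehat W=\sum_{X,Y}\Big(2\operatorname{Re}\int\hat q\mu-2\int b\,\varphi_{z\bar z}\Big).\tag{7.4}$$
Choose hyperbolic metrics on $S$ depending smoothly on the points of $\mathcal T$ and $\mathcal T^*$. Let $W$ be the resulting value of $\widehat W$.

(a) For hyperbolic metrics, $\varphi_{z\bar z}=e^{2\varphi}/4$ and the area is constant. The last integral in (7.4) therefore vanishes. The Teichmüller norm is dual to the $L^1$ norm, so (a) follows.

(b) Fix $0<\varepsilon<1$ and let $R=|p|\ge1$. All pointwise norms below are hyperbolic, and all constants are uniform for $(X,Y)$ in a compact set. Multiply the hyperbolic metric of $X$ by $e^{2u}$, where
$$e^{4u}=\varepsilon^2R^2+|q|^2,$$
and do the same on $Y$ using $q'$.

The function $u-\frac12\log R$ is $O_\varepsilon(1)$ in $C^2$. Integrate (7.4) along the conformal factors $e^{2su}$, $0\le s\le1$, for which $\mu=0$ and $b=u$. This gives
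$$\widehat W-W=O_\varepsilon(1+\log R).$$

For the new metrics, $\hat q-q$ and $\varphi_{z\bar z}$ are $O_\varepsilon(1)$. Also
$$\max(|q|,\varepsilon R)\le e^{2u}\le|q|+\varepsilon R,\qquad0\le e^{2u}-e^{-2u}|q|^2\le\varepsilon R.$$
It follows that $E_X=\|q\|+O(\varepsilon R)+O_\varepsilon(1)$.

The metric $|\alpha+\bar\beta|^2$ has area density $e^{2u}-e^{-2u}|q|^2+O_\varepsilon(1)$ relative to hyperbolic area. So $f_X|_\Pi$ has area $O(\varepsilon R)+O_\varepsilon(1)$. Its Lipschitz constant is $O_\varepsilon(\sqrt R)$. The same estimates hold for $Y$. Using (7.2), we conclude that
$$W=R+O(\varepsilon R)+O_\varepsilon(\sqrt R).$$
The constant in $O(\varepsilon R)$ does not depend on $\varepsilon$, so (b) follows. ∎

### 7.4. Counting

By Proposition 7.1(a), $W$ is constant on each irreducible component of a fibre of $\Psi$. By (b), such a component is a compact analytic subset of $Q(X)\times Q(Y)$, hence a point. So $\Psi$ has discrete fibres. Its local degree at a point is the intersection multiplicity of $\chi_X$ and $\chi_Y$ there. By (b), each set $\{W\le r\}$ is proper over $\mathcal T\times\mathcal T^*$.

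For $\mathbf x\in\mathcal T\times\mathcal T^*$, list the values of $W$ on $\Psi^{-1}(\mathbf x)$, with multiplicity, as
$$W_1(\mathbf x)\le W_2(\mathbf x)\le\cdots,$$
putting $W_k=+\infty$ if there are fewer than $k$ points.

If $r$ is not a value of $W$ on this fibre, then $\{W<r\}$ is proper over a small ball about $\mathbf x$. It is therefore a finite branched covering of that ball, of constant degree (possibly zero). Consequently each $W_k$ is continuous, with values in $\mathbb R\cup\{+\infty\}$.

Give $\mathcal T\times\mathcal T^*$ the maximum of the two Teichmüller metrics. Let $X_0$ be the midpoint of the geodesic from $X$ to $\bar Y$. There is a path of length $d/2$ from $(X_0,\bar X_0)$ to $(X,Y)$.

Fix $\varepsilon>0$. By (b), there is a constant $C$ such that $W+C\ge1$ and $|p|\le(1+\varepsilon)(W+C)$ over a compact neighbourhood of this path. There, (a) gives
$$\Big|\frac d{dt}\log(W+C)\Big|\le2(1+\varepsilon)\max(|\dot X|,|\dot Y|).$$

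Where $W_k$ is finite, and away from the branch locus of the local covering, $\log(W_k+C)$ is locally the $k$-th smallest of finitely many functions satisfying this inequality. The branch locus has real codimension at least two, so paths can be perturbed off it. By continuity, $\log(W_k+C)$ is locally $2(1+\varepsilon)$-Lipschitz wherever it is finite.

By §2, $W_k(X_0,\bar X_0)$ is finite for all $k$. Continuity and the Lipschitz bound show that $W_k$ stays finite along the path, and that
$$e^{-(1+\varepsilon)d}\le\frac{W_k(X,Y)+C}{W_k(X_0,\bar X_0)+C}\le e^{(1+\varepsilon)d}\qquad\text{for all }k.$$

By (b), $W_k$ is asymptotic to the $k$-th smallest size $r_k$ in the same fibre. By §2, $r_k(X_0,\bar X_0)\sim(k/c_g)^{1/n}$. Letting $k\to\infty$ and then $\varepsilon\to0$, we find that every limit point of $r_k(X,Y)/(k/c_g)^{1/n}$ lies in $[e^{-d},e^d]$. This is equivalent to Theorem B. ∎
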